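\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Two-point techniques for nonlinear free boundary graphs in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the slope of a monotone one-phase free boundary graph in every dimension, for viscosity solutions of an arbitrary uniformly elliptic equation $\cF(D^2u)=0$. The bound is exponential in the height of the graph, measured from one side only, and this growth is optimal. If $\cF$ is homogeneous, convex or concave, the free boundary need not be assumed to be a graph. We also prove an exponential a priori bound for the $p$-Laplacian.
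\end{abstract}
\maketitle

\section{Introduction}

This note concerns functions $u\ge0$, defined in a domain $\Omega\subset\R^n$ with $n\ge2$, which solve
\begin{equation}\label{fb}
\begin{cases}
\cF(D^2u)=0 & \text{in } \Omega^+:=\{u>0\},\\
|\nabla u|=1 & \text{on } F(u):=\partial\Omega^+\cap\Omega.
\end{cases}
\end{equation}
The only standing assumptions on the operator are
\[
\cF(0)=0,\qquad \lambda\|Y\|\le \cF(X+Y)-\cF(X)\le\Lambda\|Y\|\quad\text{for } Y\ge0.
\]

Caffarelli \cite{C} showed for the Laplacian that a Lipschitz free boundary is $C^{1,\gamma}$. His theorem was extended in \cite{W,F,DFS} to nonlinear operators which are homogeneous, or become so under blow-up. To apply such results to a free boundary which is only known to be a graph, one needs a counterpart of the gradient bound for minimal graphs of Bombieri, De Giorgi and Miranda \cite{BDM}.

The first such bound is due to De Silva \cite{D}. It applies to classical solutions, for general $\cF$ and for the $p$-Laplacian when $n=2$, and for the Laplacian when $n=3$. De Silva and Jerison \cite{DJ} then treated the Laplacian in all dimensions. Their result covers monotone energy minimizers, and monotone viscosity solutions whose free boundary is a continuous graph bounding an NTA domain. Engelstein, Fern\'andez-Real and Yu \cite{EFY} later derived minimality from the graph property, again for the Laplacian.

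These higher dimensional arguments use the energy, or the fact that $u$ and its derivatives solve the same linear equation. Neither is available for a general $\cF$. We prove the bound for every $\cF$ and every $n$, with no smoothness or NTA hypothesis, and with the optimal dependence on the height.

We write $x=(x',x_n)$, and use $B_r$ for balls of $\R^n$ and $\cB_r$ for balls of $\R^{n-1}$. A \emph{solution} of \eqref{fb} is a continuous $u\ge0$ which solves the equation in $\Omega^+$ in the viscosity sense and has the following property. If $x_0\in F(u)$, $\zeta\in C^2$, $\zeta(x_0)=0$, $\nabla\zeta(x_0)\ne0$, and $\zeta^+$ touches $u$ from above (below) at $x_0$, then $|\nabla\zeta(x_0)|\ge1$ (respectively $\le 1$).

A \emph{monotone solution} in the cylinder $\cC=\cB_R\times(M_1,M_2)$ is a solution such that
\begin{equation}\label{mono}
\begin{gathered}
u \text{ is nondecreasing in } x_n,\\
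u=0 \ \text{ if } x_n\le M_1+R,\qquad u>0\ \text{ if } x_n\ge M_2-R.
\end{gathered}
\end{equation}
Its zero set is $\{x_n\le\varphi(x')\}$ for a bounded upper semicontinuous function $\varphi$. If $\varphi_*$ is the lower semicontinuous envelope of $\varphi$, then $F(u)=\{\varphi_*\le x_n\le\varphi\}$. Thus $F(u)$ is a graph, that is, it contains no vertical segment, exactly when $\varphi$ is continuous.

\begin{thm}\label{main}
Let $n\ge2$ and let $u$ be a monotone solution in $\cC$ whose free boundary is a graph through the origin. Set
\[
H=\min\Big\{\sup_{\cB_R}\varphi,\ -\inf_{\cB_R}\varphi\Big\}.
\]
Then, for a constant $C$ depending only on $n,\lambda,\Lambda$,
\begin{equation}\label{mainest}
|\nabla u|\le C,\qquad u_n\ge C^{-1}e^{-CH/R}\qquad\text{in }\Omega^+\cap B_{R/16}.
\end{equation}
Moreover $\varphi$ is $C^1$, its gradient is locally H\"older continuous, and
\[
|\nabla\varphi(0)|\le Ce^{CH/R}.
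\]
\end{thm}

Already for the Laplacian, the exponential cannot be replaced by a function of subexponential growth (Proposition \ref{sharp}). The hypotheses of \cite[Theorem 1.1]{D}, with the parameters $M,\alpha$ used there, imply ours with $R=\alpha$ and $M_2=-M_1=M/2$. That theorem therefore holds in all dimensions, with $s=\alpha/16$ and with the constant $Ce^{CM/\alpha}$.

For the usual classes of operators, which include all Pucci, Bellman and homogeneous Isaacs operators, the graph hypothesis can be removed.

\begin{thm}\label{nograph}
Suppose that $\cF$ is positively homogeneous of degree one, or convex, or concave. Then the free boundary of every monotone solution is a graph, so that Theorem \ref{main} applies to it.
\end{thm}

We do not know whether Theorem \ref{nograph} holds for every $\cF$. Since the estimate of Theorem \ref{main} is scale invariant and one-sided, it also yields a Liouville theorem. For rigidity results in the case of the Laplacian, see \cite{EFY,ELZ}.

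\begin{cor}\label{liouville}
Let $u$ solve \eqref{fb} in $\R^n$ and be nondecreasing in $x_n$. Assume that $\{u=0\}=\{x_n\le\varphi(x')\}$ with $\varphi:\R^{n-1}\to\R$ continuous and $\varphi(0)=0$. If $\varphi/(1+|x'|)$ is bounded above or bounded below, then $u=(x\cdot\nu)^+$ for a unit vector $\nu$.
\end{cor}

Section 2 contains estimates for a single solution. Section 3 contains the main step, a Harnack inequality up to the free boundary for the gap between two ordered solutions. Theorems \ref{main} and \ref{nograph} are proved in Sections 4 and 5. In Section 6 we extend to all dimensions the a priori slope bound of \cite{D} for the $p$-Laplacian. Section 7 gives the example which shows optimality.

\section{Preliminary lemmas.}

Positive constants depending only on $n,\lambda,\Lambda$ are called universal and are denoted by $c,C$. The function $u(rx)/r$ solves \eqref{fb} for the operator $\cF_r(X)=r\cF(X/r)$, which has the same ellipticity constants. We may therefore normalize monotone solutions by
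\begin{equation}\label{norm}
R=8,\qquad 0\in F(u).
\end{equation}
We then put $\cC'=\cB_6\times(M_1+2,M_2-2)\supset B_6$.

Let $\cM^\pm$ be the Pucci operators with constants $\lambda/n,\Lambda$. Let $\cS$ be the class of viscosity solutions of $\cM^-(D^2w)\le0\le\cM^+(D^2w)$. We use the following facts from \cite{CC}.
\begin{itemize}
\item Functions in $\cS$ satisfy the Harnack inequality and interior H\"older estimates. Supersolutions of $\cM^-$ satisfy the weak Harnack inequality, and subsolutions of $\cM^+$ satisfy the local maximum principle (Chapter 4).
\item A supersolution minus a subsolution of $\cF=0$ is a supersolution of $\cM^-$ (Theorem 5.3).
\item Solutions of $\cF=0$ have interior $C^{1,\gamma}$ estimates (Corollary 5.7), and interior $C^{2,\gamma}$ estimates if $\cF$ is concave (Theorem 6.6).
\end{itemize}
In particular, solutions of $\cF=0$, their differences and their directional derivatives belong to $\cS$. We fix a universal $q\ge1$ such that
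\[
\Gamma(x)=|x|^{-q}\quad\text{satisfies}\quad \cM^-(D^2\Gamma)\ge|x|^{-q-2}.
\]
Finally, $d(x)$ is the distance from $x$ to $\{u=0\}$.

The three lemmas below adapt known arguments; compare \cite[Lemma 2.1]{D}, \cite[Section 2.2, Step 1]{DJ} and \cite{CS}.

\begin{lem}\label{lip}
Let $u$ solve \eqref{fb} in $B_1(x)$, with $u(x)>0$. If $d(x)<1$, then $u(x)\le Cd(x)$. In all cases $|\nabla u(x)|\le C(1+u(x))$.
\end{lem}

\begin{proof}
Suppose $d=d(x)<1$. By the Harnack inequality and comparison,
\[
u(z)\ge c\,u(x)\big(\Gamma((z-x)/d)-1\big)\quad\text{for } d/2\le|z-x|\le d.
\]
The free boundary condition at a point of $F(u)\cap\partial B_d(x)$ gives $u(x)\le Cd$. The second assertion follows from the interior estimate $|\nabla u(x)|\le Cu(x)/\min\{d,1\}$.
\end{proof}

Thus $\log(1+u)$ has a universal Lipschitz constant on convex sets at distance at least $1$ from $\partial\Omega$. Under \eqref{norm}, $u$ itself has a universal Lipschitz constant in $B_6$.

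\begin{lem}\label{nondeg}
Let $u$ be a monotone solution satisfying \eqref{norm}. There are universal constants $c_0,c_1,C_0,\sigma$ and $\beta\ge1$ with the following properties.
\begin{enumerate}
\item $u\ge c\min\{d,1\}$ in $\cC'$.
\item If $x\in B_3$ and $0<u(x)\le\ell\le c_0$, there is $y\in B_{C_0\ell}(x)$ with $u(y)\ge\ell$ such that
\[
w(x)\ge c\,(u(x)/\ell)^\beta\,w(y)
\]
for every $w\ge0$ which belongs to $\cS$ in $\Omega^+\cap B_{C_0\ell}(x)$.
\item $\max_{\overline B_r(x)}u\ge c_1r$ for $x\in\overline{\Omega^+}\cap B_3$ and $r\le1$.
\item $|\{0<u\le\ell\}\cap B_r(x)|\le C(\ell/r)^\sigma r^n$ for $\ell>0$, $r\le 1$ and $B_r(x)\subset B_2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $u(x)>0$ and $r=\frac12\min\{d(x),1\}$. Put $\zeta(z)=c_2r(2^q-\Gamma(z/r))$, with $c_2$ so small that $|\nabla\zeta|<1$ on $\partial B_{r/2}=\{\zeta=0\}$. Then $\cM^+(D^2\zeta)<0$, $\zeta^+=0$ in $B_{r/2}$, and $\zeta=c_3r$ on $\partial B_r$.

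Suppose that $u(x)/r$ is below a small universal constant. By the Harnack inequality $u<c_3r$ on $\overline B_r(x)$. By monotonicity the same holds on $\overline B_r(x_t)$, where $x_t=x-te_n$ and $0\le t\le t_0:=x_n-M_1-4$. Take the largest $t\in[0,t_0]$ for which
\[
u(z)\ge\zeta^+(z-x_t)\quad\text{at some } z\in\overline{\Omega^+}\cap\overline B_r(x_t).
\]
This property holds for $t=0$, and it fails for $t=t_0$ by \eqref{mono}. Hence $u\le\zeta^+(\cdot-x_t)$ in $\overline B_r(x_t)$, with equality at $z$. The point $z$ is neither on $\partial B_r(x_t)$ nor in $B_{r/2}(x_t)$. The equation excludes the open annulus, and the free boundary condition excludes $\partial B_{r/2}(x_t)$. This is a contradiction.

(2) Start from $x_0=x$. As long as $u(x_k)<\ell$, let $x_{k+1}$ be a maximum point of $u$ in $\overline B_{d_k}(x_k)$, where $d_k=d(x_k)$. By (1) and Lemma \ref{lip}, $d_k$ is comparable to $u(x_k)$. Hence $u\le u(x_k)/2$ somewhere in $B_{(1-c)d_k}(x_k)$. The Harnack inequality for $u(x_{k+1})-u$ then gives $u(x_{k+1})\ge(1+c)u(x_k)$.

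In particular $d(x_{k+1})\ge cd_k$. So the segment $[x_k,x_{k+1}]$ is at distance at least $cd_k$ from the zero set, and $w(x_k)\ge cw(x_{k+1})$. The process stops after at most $1+C\log(\ell/u(x))$ steps, and $\sum d_k\le C\ell$. For $c_0$ small it stays in $B_4$. Take $y$ to be its last point.

(3) Apply (2) with $\ell=c_1r$ at points of $\Omega^+$ where $u\le \ell$, and use continuity.

(4) Let $Q\subset B_3$ be a cube of side $s\in[C\ell,1]$. Either $u=0$ on the concentric cube of side $s/2$, or, by (3) and the Lipschitz bound, $Q$ contains a ball of radius $cs$ on which $u>\ell$. So there is a universal integer $k$ such that, when $Q$ is divided into $k^n$ equal cubes, one of them misses $\{0<u\le\ell\}$. Repeating this down to cubes of side comparable to $\ell$ gives the estimate.
\end{proof}

The height of the free boundary enters the estimate of Theorem \ref{main} only through the next lemma, which does not require $F(u)$ to be a graph.

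\begin{lem}\label{interior}
Let $u$ be a monotone solution satisfying \eqref{norm}, and define $H$ as in Theorem \ref{main}. If $y\in B_2$ and $u(y)\ge h>0$, then $u_n(y)\ge e^{-C_h(1+H)}$, where $C_h$ depends only on $h,n,\lambda,\Lambda$.
\end{lem}

\begin{proof}
We may assume that $h$ is small. We construct a path starting at $y$. If $H=-\inf\varphi$, move down until $u=h/2$. If $H=\sup\varphi$, move up to height $H+2$, then horizontally to the axis $\{x'=0\}$, then down until $u=h/2$. In the second case $u\ge h$ on the horizontal part, by Lemma \ref{nondeg}(1), and the descent ends above the origin.

In both cases the path lies in $\cC'\cap\{u\ge h/2\}$, so $d\ge ch$ along it. Its length is at most $C(1+H)$. The Harnack inequality gives $u_n\le e^{C_h(1+H)}u_n(y)$ on the path. Since $u$ drops by at least $h/2$ on the last vertical part, the lemma follows.
\end{proof}

\section{A Harnack inequality for ordered solutions.}

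We fix $h_0=\min\{c_0,\,c_1,\,1/(8C_0)\}$.

\begin{prop}\label{harnack}
Let $u$ be a monotone solution satisfying \eqref{norm}, and let $0<m\le r\le1$. Let $V\ge u$ solve \eqref{fb} in $B_{2r}$, with $V>0$ on $F(u)\cap B_r$. If
\[
V-u\ge m\quad\text{on } B_r\cap\{u\ge h_0r\},
\]
then $V-u\ge cm$ on $\overline{\Omega^+}\cap B_{r/2}$, with $c$ universal.
\end{prop}

The idea of carrying an interior gap to the free boundary comes from \cite{C} and is also the basis of \cite{DJ}. In place of the continuous families of comparison functions used there, we double the variables, in the spirit of \cite{IL}. Multiples of $V$ need not solve the equation, so we use the dilations $\theta^{-2}V(\theta x)$, which do.

For $P=(\xi,s)\in\R^n\times\R$ define
\[
\Phi(P)=s+|P|,\qquad\text{so that}\qquad \Phi_\xi=\frac{\xi}{|P|},\quad \Phi_s=\frac{\Phi}{|P|}.
\]
This function is adapted to the free boundary condition because, wherever $\Phi>0$,
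\begin{equation}\label{sign}
|\Phi_\xi|\le\Phi_s\ \text{ if } s\ge0,\qquad |\Phi_\xi|>\Phi_s\ \text{ if } s<0.
\end{equation}
We also record that, for $P\ne0$,
\begin{equation}\label{taylor}
\Phi(P+P')\le\Phi(P)+\nabla\Phi(P)\cdot P'+\frac{|P'|^2}{2|P|}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{harnack}]
By scaling, $r=1$. Put $G=V-u$. The function $\log(1+V)$ has a universal Lipschitz constant in $\overline B_1$, and $u\le C$ there. So either $G\ge1$ in $B_1$, and we are done, or both $u$ and $V$ have a universal Lipschitz constant in $\overline B_1$. Assume the latter. Lemma \ref{nondeg}(2) with $\ell=h_0$ gives
\begin{equation}\label{poly}
G\ge c\,u^\beta m\quad\text{in }\Omega^+\cap\overline B_{3/4}.
\end{equation}
Together with the hypothesis on $F(u)$, this shows that $G>0$ on the compact set $\overline{\Omega^+}\cap\overline B_{3/4}$.

\smallskip\noindent\textit{Step 1. The two-point function.}
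For $x\in\overline{\Omega^+}\cap B_{3/4}$ and $y\in\overline B_1$ let
\[
P=(\xi,s)=\big(y-x,\ V(y)-u(x)\big),\qquad D(x,y)=\Phi(P).
\]
Since $s\ge G(x)-C|\xi|$, we have
\begin{equation}\label{comp}
G(x)\le C|P|,\qquad c|P|\le D(x,y)\le2|P|,\qquad c\le\Phi_s(P)\le2.
\end{equation}
Let $\eta(x)=3/4-|x|$. By \eqref{comp}, $D(x,y)/\eta(x)^\beta$ attains a positive minimum $\mu$ at some pair $(x_1,y_1)$. As $D(x,x)=2G(x)$, it is enough to prove $\mu\ge cm$. We may therefore assume $\mu\le\mu_0$, a small universal constant.

Let $\rho=\delta\eta(x_1)$, with $\delta\le1/2$ universal and to be chosen. In Steps 2 and 3 we replace $u$ and $V$ by $u(x_1+\rho x)/\rho$ and $V(x_1+\rho x)/\rho$, and keep the same notation. The inequalities \eqref{comp} are unchanged. Set
\[
\eps=\mu\,\eta(x_1)^\beta/\rho\le\mu_0/\delta .
\]
In the new variables,
\begin{equation}\label{almost}
\begin{gathered}
D(0,y_1)=\eps,\qquad |y_1|\le C\eps,\\
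D(x,y)\ge(1-\beta\delta)\eps\quad\text{for } x\in\overline{\Omega^+}\cap\overline B_1,\ y\in\overline B_2.
\end{gathered}
\end{equation}

\noindent\textbf{Claim.} \textit{For a universal $h>0$ there are $\bar x\in B_1$ and $\bar y\in B_2$ with $u(\bar x)\ge h$ and $D(\bar x,\bar y)\le2\eps$.}

\smallskip
The Claim finishes the proof. Indeed, in the original variables, \eqref{poly} and \eqref{comp} give
\[
c(h\rho)^\beta m\le G(x_1+\rho\bar x)\le C\eps\rho=C\mu(\rho/\delta)^\beta,
\]
and so $\mu\ge cm$.

\smallskip\noindent\textit{Step 2. A perturbed minimum.}
By Lemma \ref{nondeg}(3) there is $z_0\in\overline B_{1/4}$ with $u(z_0)\ge c_1/4$. Let $h\le c_1/8$. If $u(0)\ge h$, the pair $(0,y_1)$ proves the Claim. Otherwise the origin belongs to
\[
X=\overline{\Omega^+}\cap\{u\le h\}\cap\overline B_1,
\]
a set whose distance from $z_0$ has a universal lower bound independent of $h$. The function $g(x)=\Gamma(x-z_0)-\Gamma(z_0)$ satisfies $g(0)=0$ and $g\le-2$ on $\partial B_1$. Moreover
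\[
|g|+|\nabla g|<K,\qquad \cM^-(D^2g)\ge c\qquad\text{on } X,
\]
with $K$ and $c$ universal and independent of $h$. We fix $h=\min\{c_1/8,1/K\}$. Next we take a small universal $\tau\le 1/(K+1)$, determined in Step 3. Then we put $\delta=\tau/(2\beta)$, and choose $\mu_0$ last.

Let $(\bar x,\bar y)$ minimize
\[
\Psi(x,y)=D(x,y)-\eps\tau\big(g(x)+Ku(x)\big)\quad\text{over } X\times\overline B_2.
\]
We have $\Psi(0,y_1)\le\eps$. If $|x|=1$, then \eqref{almost} gives $\Psi\ge(1-\tau/2+2\tau-\tau)\eps>\eps$. Hence $|\bar x|<1$ and
\[
\eps/2\le D(\bar x,\bar y)\le2\eps.
\]
By \eqref{comp}, $|\bar y-\bar x|\le C\eps$, so $\bar y\in B_2$ if $\mu_0$ is small. It remains to show that $u(\bar x)=h$.

\smallskip\noindent\textit{Step 3. The case $u(\bar x)<h$ cannot occur.}
From now on $P=(\xi,s)$ and the derivatives of $\Phi$ are evaluated at $(\bar x,\bar y)$. There are three possibilities.

\smallskip
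(a) $u(\bar x)=0$. Then $\bar x\in F(u)$ and $s\ge0$. The equation
\[
\Phi\big(\bar y-x,V(\bar y)-t\big)-\eps\tau\big(g(x)+Kt\big)=\Psi(\bar x,\bar y)
\]
defines a smooth function $t=\zeta(x)$ near $\bar x$, with $\zeta(\bar x)=0$. Its left side decreases in $t$, so minimality gives $u\le\zeta^+$ near $\bar x$. Lemma \ref{nondeg}(3) forces $\nabla\zeta(\bar x)\neq0$. But by \eqref{sign},
\[
|\nabla\zeta(\bar x)|\le\frac{|\Phi_\xi|+\eps\tau|\nabla g|}{\Phi_s+\eps\tau K}<1,
\]
which contradicts the free boundary condition for $u$.

\smallskip
(b) $u(\bar x)>0$ and $V(\bar y)=0$. Then $s<0$. The equation $\Phi(y-\bar x,t-u(\bar x))=D(\bar x,\bar y)$ defines a smooth function $t=\zeta(y)$ with $\zeta(\bar y)=0$. Minimality gives $V\ge\zeta^+$ near $\bar y$. By \eqref{sign}, $|\nabla\zeta(\bar y)|=|\Phi_\xi|/\Phi_s>1$. Thus $\bar y\in F(V)$, and the free boundary condition for $V$ is violated.

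\smallskip
(c) $u(\bar x)>0$ and $V(\bar y)>0$. Define $\theta>1$ by
\[
\theta^2=1+\eps\tau K/\Phi_s,\qquad\text{so that}\qquad \theta-1\le C\eps\tau.
\]
We restrict $\Psi$ to the pairs $(\bar x+z,\bar y+\theta z)$ with $z$ small. For these,
\[
\xi(z)=\xi+(\theta-1)z,\qquad s(z)=V(\bar y+\theta z)-u(\bar x+z).
\]
The function $s(z)$ is $C^1$, and the first order condition at $z=0$ is
\[
(\theta-1)\Phi_\xi+\Phi_s\nabla s(0)=\eps\tau(\nabla g+K\nabla u)(\bar x).
\]
Hence $|\nabla s(0)|\le C\eps\tau$, and $|(\xi(z),s(z))-P|\le C\eps\tau|z|$ for small $z$. Since $|P|\ge\eps/4$, inequality \eqref{taylor} shows that
\begin{equation}\label{touch}
\big[\Phi_s\,s(z)-\eps\tau Ku(\bar x+z)\big]+(\theta-1)\Phi_\xi\cdot z-\eps\tau g(\bar x+z)+C\eps\tau^2|z|^2
\end{equation}
has a local minimum at $z=0$. By the choice of $\theta$, the expression in brackets equals
\[
\Phi_s\theta^2\big[\theta^{-2}V(\bar y+\theta z)-u(\bar x+z)\big].
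\]
This is a positive multiple of the difference of two solutions of the same equation, so it belongs to $\cS$. Therefore \eqref{touch} implies
\[
\cM^-\big(D^2g(\bar x)-2C\tau I\big)\le0.
\]
The constant $C$ does not depend on $\tau$, and $\cM^-(D^2g(\bar x))\ge c$. For $\tau$ small this is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{main}. General operators.}

Assume \eqref{norm}. For $0<t\le1$ let $V=u(\cdot+te_n)$. Then $V\ge u$, and $V>0$ on $F(u)$ because $F(u)$ is a graph. By Lemma \ref{interior},
\[
V-u\ge te^{-C(1+H)}\quad\text{on } B_1\cap\{u\ge h_0\}.
\]
We apply Proposition \ref{harnack} with $r=1$, divide by $t$ and let $t\to0$. This gives $u_n\ge ce^{-C(1+H)}$ in $\Omega^+\cap B_{1/2}$. Together with Lemma \ref{lip}, it proves \eqref{mainest}.

We turn to the regularity of $\varphi$. The results quoted in the introduction do not cover all our operators, so we deduce it from Proposition \ref{harnack}, by enlarging the cone of monotonicity as in \cite{C}. With $L=Ce^{CH}\ge1$ we have
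\begin{equation}\label{L}
u_n\ge1/L,\qquad|\nabla u|\le Lu_n\qquad\text{in }\Omega^+\cap B_{1/2}.
\end{equation}
If $\partial_eu\ge0$ in the part of a ball where $u>0$, then $u$ is nondecreasing in the direction $e$ in the whole ball. Hence \eqref{L} implies that $u>0$ in $\{x_n>L|x'|\}\cap B_{1/2}$.

Fix $k<n$ and put $f=u_k/u_n$. Let $\omega(r)$ be the oscillation of $f$ in $\Omega^+\cap B_r$. We claim that
\begin{equation}\label{osc}
\omega(r/2)\le(1-c_L)\,\omega(5Lr)\qquad\text{if } 5Lr\le1/4,
\end{equation}
where $c_L$ denotes positive constants which depend also on $L$.

Let $f_-$ and $f_+$ be the infimum and supremum of $f$ in $\Omega^+\cap B_{5Lr}$, and assume $\omega=f_+-f_->0$. For both $e=e_k-f_-e_n$ and $e=f_+e_n-e_k$ we have $\partial_eu\ge0$ in this set. For one of them, $\partial_eu(3Lre_n)\ge\omega/(2L)$.

Any point of $\overline B_r\cap\{u\ge h_0r\}$ is joined to $3Lre_n$ by a vertical segment followed by a horizontal one. This path lies in $B_{4Lr}\cap\{d\ge cr\}$. By the Harnack inequality, $\partial_eu\ge c_L\omega$ near $\overline B_r\cap\{u\ge h_0r\}$.

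For small $t>0$ let $V=u(\cdot+te+t^2e_n)$. In $B_{2r}$ we have $V\ge u(\cdot+t^2e_n)$, so Proposition \ref{harnack} applies with $m=c_L\omega t$. Letting $t\to0$ we find $\partial_eu\ge c_L\omega$ in $\Omega^+\cap B_{r/2}$. Since $u_n\le C$, this proves \eqref{osc}.

The same argument applies, with uniform constants, at every $x_0\in F(u)\cap B_{1/4}$. So $f$ has a limit $f(x_0)$ at each such point, and $|f(x)-f(x_0)|\le C_L|x-x_0|^\gamma$ for nearby $x\in\Omega^+$, with $\gamma>0$ depending on $L$. Near the origin the level sets $\{u=t\}$ are graphs of functions $\varphi_t$, with $0\le\varphi_t-\varphi\le Lt$ and $\partial_k\varphi_t=-f(x',\varphi_t)$. Letting $t\to0$, we see that $\varphi$ is $C^{1,\gamma}$ near $0$ and $|\nabla\varphi(0)|\le L$. Any free boundary point can be taken as the origin of a smaller cylinder, so the proof is complete. \qed

\begin{proof}[Proof of Corollary \ref{liouville}]
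Theorem \ref{main} applies for every $R$, and $H/R$ stays bounded as $R\to\infty$. Thus \eqref{L} holds in all of $\Omega^+$ with a fixed $L$, and by scaling \eqref{osc} holds for all $r>0$. Since $\omega\le2L$, each quotient $u_k/u_n$ is constant. Hence $u$ is a nondecreasing function of $x\cdot\nu$ for some unit vector $\nu$. It is linear where it is positive, by the equation, and its slope is $1$, by the free boundary condition.
\end{proof}

\section{Proof of Theorem \ref{nograph}. Homogeneous, convex and concave operators.}

We compare $u$ near the two ends of a suitable vertical segment of $F(u)$, and show that the ratio of the two functions would be unbounded. A related comparison is behind the strong maximum principle for minimizers in \cite{ESV}.

\smallskip\noindent\textit{Step 1. Choice of the segment.}
The function $j=\varphi-\varphi_*\ge0$ is bounded and upper semicontinuous. Suppose that $j(x_1')>0$ for some $x_1'$. For $L\ge1$ large, $j-L|x'-x_1'|$ has a positive maximum inside $\cB_R$. After translating, restricting and rescaling, we may assume \eqref{norm} and
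\[
\varphi_*(0)=0,\qquad j_0:=\varphi(0)>0,\qquad j(x')\le j_0+L|x'|.
\]
Let $G(x)=u(x+j_0e_n)-u(x)$. In $B_2$ we have $0\le G\le C|x|$ by Lemma \ref{lip}, and $G>0$ where $u>0$ by Lemma \ref{interior}.

Suppose $2Lr\le\min\{j_0,1\}$. The solution $V=u(\cdot+(j_0+2Lr)e_n)$ is positive on $F(u)\cap B_r$. By monotonicity, $V-u\le G+G(\cdot+2Lre_n)$. So Proposition \ref{harnack} gives the following: if $0<m\le r$ and $G\ge m$ on $B_r\cap\{u\ge h_0r\}$, then
\begin{equation}\label{twoends}
G(x)+G(x+2Lre_n)\ge cm\quad\text{for } x\in\Omega^+\cap B_{r/2}.
\end{equation}

\smallskip\noindent\textit{Step 2. Blow-up.}
Let $h\le h_0$ be a small universal constant, fixed in Step 3. For $r\le1$ put
\[
A(r)=r^{-1}\min\{G(x):\ x\in\overline B_r,\ u(x)\ge hr\}.
\]
The set on the right is nonempty by Lemma \ref{nondeg}(3), and $0<A\le C$. For each integer $i\ge1$ there is $r_i\le1/i$ such that
\begin{equation}\label{scales}
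A(\theta r_i)\le2A(r_i)\quad\text{for all }\theta\in[1/i,1].
\end{equation}
To find it, start from $r=1/i$ and replace $r$ by $\theta r$ whenever the inequality fails. Each replacement doubles $A$, so the process stops.

Write $A_i=A(r_i)$ and
\[
v_i(x)=\frac{u(r_ix)}{r_i},\qquad W_i(x)=\frac{G(r_ix)}{A_ir_i}.
\]
Along a subsequence, $v_i\to v$ locally uniformly in $\R^n$. By the Harnack inequality and the H\"older estimate, we may also assume that on each component of $\{v>0\}$ the $W_i$ converge locally uniformly, either to a function in $\cS$ or to $+\infty$. Call the limit $W$. All inequalities involving $W$ are understood on $\{v>0\}$. The limits have four properties.

\begin{enumerate}\renewcommand{\theenumi}{\roman{enumi}}
\item $v$ is nondecreasing in $x_n$, has a universal Lipschitz constant, and satisfies $v\le C|x'|$. The estimate of Lemma \ref{nondeg}(4) holds for $v$ in every ball.
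\item $W\ge1$ on $B_1\cap\{v>h\}$, and $\inf_{B_r}W/v\le2/h$ for every $r>0$.
\item If $a>0$ and $W\ge av$ in $B_{2\rho}$, then $W(x)+W(x+2L\rho e_n)\ge ca\rho$ for $x\in B_{\rho/2}$.
\item For every $a\ge0$, $\cM^-(D^2(W-av))\le0$ wherever $W$ is finite.
\end{enumerate}

For (i), note that $u$ vanishes on the axis below height $j_0$, and use Fatou's lemma for the measure estimate. Property (ii) follows from the definition of $A_i$ and from \eqref{scales}. In (iii) we have $a\le2/h$ by (ii), and $W_i\ge ah_0\rho/4$ on $B_\rho\cap\{v_i\ge h_0\rho\}$ for large $i$. So \eqref{twoends} applies with $r=\rho r_i$ and $m=cA_ia\rho r_i\le r$, and we pass to the limit.

The hypothesis on $\cF$ is used only for (iv). Let $\kappa_i=1+aA_i$, and fix $\bar\kappa>1$ with $\kappa_i\le\bar\kappa$ for all $i$. Then
\[
A_i(W_i-av_i)=(v_i+A_iW_i)-\kappa_iv_i,
\]
and $v_i+A_iW_i$ solves $\cF_{r_i}=0$ in $\{v_i>0\}$. It suffices to show that, locally uniformly in $\{v>0\}$,
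\begin{equation}\label{multiple}
\cF_{r_i}(\kappa_iD^2v_i)\ge-o(A_i).
\end{equation}
If $\cF$ is homogeneous or convex, then $\cF_r(\kappa X)\ge\kappa\cF_r(X)$ for $\kappa\ge1$. So $\kappa_iv_i$ is a viscosity subsolution, and there is no error term.

If $\cF$ is concave, the operators $\cF_r$ are monotone in $r$ and uniformly Lipschitz. As $r\to0$ they converge locally uniformly to a homogeneous operator. The $v_i$ are locally bounded in $C^2$, so $\cF_{r_i}(\bar\kappa D^2v_i)\to0$ locally uniformly. Concavity and $\cF_{r_i}(D^2v_i)=0$ give
\[
\cF_{r_i}(\kappa_iD^2v_i)\ge\frac{aA_i}{\bar\kappa-1}\,\cF_{r_i}(\bar\kappa D^2v_i),
\]
which is \eqref{multiple}.

\smallskip\noindent\textit{Step 3. A boundary Harnack estimate.}
Let $a\ge0$ and $b>0$. We show that if $W\ge av$ in $B_r$ and $W\ge(a+b)v$ in $B_r\cap\{v>hr\}$, then
\begin{equation}\label{bh}
W\ge(a+b/2)v\quad\text{in }B_{r/2}.
\end{equation}
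The argument is a version of the iteration of De Silva and Savin \cite{DS}; see also \cite{MTV}. It uses only (i) and (iv), which are scale invariant, so we take $r=1$.

Let $\ell_k=2^{-k}h$, $\rho_0=1$ and $\rho_{k+1}=\rho_k-\sqrt{\ell_k}$. Suppose that $W\ge(a+b_k)v$ in $B_{\rho_k}\cap\{v>\ell_k\}$, which holds for $k=0$ with $b_0=b$. Let $w=((a+b_k)v-W)^+$, extended by zero to $\{v=0\}$.

In $B_{\rho_k}$ we have $w\le b_kv$, so $w$ is continuous. It is a subsolution of $\cM^+$ by (iv), and it vanishes outside $\{0<v\le\ell_k\}$. The local maximum principle in balls of radius $\sqrt{\ell_k}$, combined with (i), gives
\[
w\le Cb_k\ell_k^{1+\sigma/2}\quad\text{in }B_{\rho_{k+1}}.
\]
So the induction continues with $b_{k+1}=(1-2C\ell_k^{\sigma/2})b_k$. For $h$ small and universal, $\rho_k\ge1/2$ and $b_k\ge b/2$ for all $k$. This proves \eqref{bh}.

\smallskip\noindent\textit{Step 4. Conclusion.}
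By (ii) and Step 3 with $a=0$, we have $W\ge cv$ in $B_{1/2}$. We claim that for a large universal $N$ and all $a,r>0$,
\begin{equation}\label{gain}
W\ge av\ \text{ in }B_{4LNr}\quad\Longrightarrow\quad W\ge(1+c_L)av\ \text{ in }B_{r/2}.
\end{equation}
Iterating \eqref{gain} contradicts (ii), and so proves the theorem.

Let $x\in B_r$ with $v(x)>hr$ and $W(x)<\infty$. By (i), we have $0<v\le Cr$ in a $cr$-neighborhood $T\subset B_{4LNr}$ of the segment from $x$ to $x+2LNre_n$. By (iii) with $\rho=Nr$, we have $W\ge caNr$ at one of the two endpoints. By the Harnack inequality the same holds, with a smaller $c$, on a ball of radius comparable to $r$ about that endpoint. For $N$ large it follows that $W-av\ge ar$ on this ball.

Now $W-av$ is a nonnegative supersolution in $T$. The weak Harnack inequality along the segment gives
\[
(W-av)(x)\ge c_L\,ar\ge c_L'\,av(x).
\]
Step 3 then yields \eqref{gain}. \qed

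\section{The $p$-Laplace operator.}

Let $1<p<\infty$. As in \cite{D}, we now consider classical solutions. Thus $F(u)$ is a $C^2$ hypersurface, $u$ is $C^2$ up to $F(u)$, and
\begin{equation}\label{fbp}
\begin{cases}
\operatorname{div}(|\nabla u|^{p-2}\nabla u)=0&\text{in }\Omega^+,\\
|\nabla u|=1&\text{on }F(u),\\
u_n>0&\text{on }\Omega^+\cup F(u).
\end{cases}
\end{equation}
In this section constants depend only on $n$ and $p$.

\begin{thm}\label{mainp}
Let $n\ge2$, and let $u$ be a classical solution of \eqref{fbp} in $\cC$ which satisfies \eqref{mono} and $\varphi(0)=0$. Set $H=-\inf_{\cB_R}\varphi$. Then
\[
|\nabla\varphi(x')|\le Ce^{CH/R}\qquad\text{whenever }(x',\varphi(x'))\in B_{R/16}.
\]
\end{thm}

Assume \eqref{norm}, and set
\[
w=|\nabla u|,\qquad \nu=\nabla u/w,\qquad \cA=w^{p-2}\big(I+(p-2)\nu\otimes\nu\big),\qquad \cL=\operatorname{div}(\cA\nabla\,\cdot\,).
\]
Since $w>0$, the function $u$ is smooth in $\Omega^+$ and $\cL u_k=0$ for each $k$. Also $\operatorname{tr}(\cA D^2u)=0$, so $u\in\cS$ with constants depending on $n$ and $p$. Using the interior $C^{1,\gamma}$ estimate for $p$-harmonic functions \cite{DB}, Lemmas \ref{lip} and \ref{nondeg} hold with the same proofs.

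The difficulty is that $\cL$ degenerates where $w$ is small, so the Harnack chains for $u_n$ are no longer available. We use instead an integral argument which only involves points where $w$ is bounded below.

\begin{lem}\label{interiorp}
Let $0<h,\theta<1$. If $y\in B_1$, $u(y)\ge h$ and $w(y)\ge\theta$, then $u_n(y)\ge e^{-C(1+H)}$, with $C$ depending also on $h$ and $\theta$.
\end{lem}

\begin{proof}
Let $y_s=y-se_n$. Let $S\le1+H$ be the first $s>0$ at which $u(y_s)=h/2$ or $w(y_s)=\theta/2$. For $s\le S$ we have $h/2\le u(y_s)\le C$. Hence there is $\delta>0$, depending on $h$ and $\theta$, such that $u>0$ and $|\nabla u-\nabla u(y_s)|\le\theta/8$ in $B_{2\delta}(y_s)$.

In these balls $\cL$ is uniformly elliptic. Moser's Harnack inequality for $u_n$ (see \cite[Chapter 8]{GT}) gives
\[
0\le u(y+z)-u(y_S+z)\le e^{C(1+H)}u_n(y)\qquad\text{for }|z|\le\delta.
\]
If $u(y_S)=h/2$, the middle term is at least $h/2$ for $z=0$. If $w(y_S)=\theta/2$, it is at least $\delta(7\theta/8-5\theta/8)$ for $z=\delta\nu(y)$.
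\end{proof}

\begin{proof}[Proof of Theorem \ref{mainp}]
Write $|\xi|_\cA^2=\cA\xi\cdot\xi$. At a given point, use for a moment rotated coordinates in which $\nu=e_1$. Then $\nabla w=\nabla u_1$ and $(p-1)u_{11}=-\sum_{k\ge2}u_{kk}$. This gives the refined Kato inequality
\[
w\cL w=\sum_{k\ge2}|\nabla u_k|_\cA^2\ge w^{p-2}\sum_{k\ge2}\big((p-1)u_{1k}^2+u_{kk}^2\big)\ge\frac{p-1}{n-1}|\nabla w|_\cA^2.
\]
Hence $\cL(w^a)\ge0$ for $a=\max\{\frac12,1-\frac{p-1}{n-1}\}<1$. Fix $a<N_\infty<N_0<1$. For $N\in[N_\infty,N_0]$ let
\[
f=f_N(w)=\Big(1+\frac{w^a-1}{N}\Big)_+^{N/a}.
\]
Then $f_N(1)=f_N'(1)=1$, and $f_N$ is nondecreasing in $N$. It vanishes for $w\le\theta:=(1-N_0)^{1/a}$, so $\cA$ is uniformly elliptic in $B_1\cap\{f>0\}$. On this set $f\cL f\ge(1-a/N)|\nabla f|_\cA^2$. Therefore $\psi=\log(f/u_n)$ satisfies
\begin{equation}\label{psi}
\operatorname{div}(f^2\cA\nabla\psi)=f\cL f+f^2|\nabla\psi|_\cA^2\ge c\big(|\nabla f|^2+f^2|\nabla\psi|^2\big).
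\end{equation}

Since $w=1$ on $F(u)$, we have $D^2u\,\nu=u_{\nu\nu}\nu$ there. Thus $\partial_\nu f=u_{\nu\nu}f$ and $\partial_\nu u_n=u_{\nu\nu}u_n$, so that $\cA\nabla\psi\cdot\nu=0$ on $F(u)$. This is the boundary cancellation used in \cite{D}.

Multiply \eqref{psi} by $\eta^2\chi(\psi)$, where $\eta\in C_c^1(B_1)$ and $\chi\ge0$ is smooth, nondecreasing and zero on $(-\infty,k]$. On the support of this product $f$ is bounded away from zero. Integrate by parts on $\{u>t\}$ and let $t\to0$. The boundary term tends to zero, and the term containing $\chi'$ has a favorable sign. Using the Cauchy--Schwarz inequality, and letting $\chi$ increase to the indicator of $(k,\infty)$, we obtain
\begin{equation}\label{cacc}
\int_{\{\psi>k\}}\big(|\nabla f|^2+f^2|\nabla\psi|^2\big)\eta^2\le C\int_{\{\psi>k\}}|\nabla\eta|^2.
\end{equation}

Next, let $\zeta\ge0$ be Lipschitz on $\overline{\Omega^+}$ with compact support in $B_1$. By \eqref{fbp},
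\[
\int_{F(u)}\zeta=-\int_{\Omega^+}w^{p-2}\nabla u\cdot\nabla\zeta\le C\int_{\Omega^+}|\nabla\zeta|.
\]
The Sobolev inequality in $BV(\R^n)$, applied to the extension of $\zeta$ by zero, gives
\begin{equation}\label{sob}
\|\zeta\|_{L^{n/(n-1)}(\Omega^+)}\le C\int_{\Omega^+}|\nabla\zeta|.
\end{equation}

We now run a De Giorgi iteration in which $N$ changes together with the level. (An iteration of this type is used for stable free boundaries in \cite{KW}.) For $j\ge0$ let
\[
N_j=N_\infty+2^{-j}(N_0-N_\infty),\qquad k_j=k+1-2^{-j},\qquad r_j=\tfrac12+2^{-j-1}.
\]
Let $f_j,\psi_j$ correspond to $N_j$, and put $E_j=\Omega^+\cap B_{r_j}\cap\{f_j>e^{k_j}u_n\}$. Take a cutoff $\eta\in C^1_c(B_{r_j})$ with $0\le\eta\le1$, $\eta=1$ on $B_{r_{j+1}}$ and $|\nabla\eta|\le C2^j$. Let
\[
\zeta=\eta f_j\min\{(\psi_j-k_j)^+,1\}.
\]
By \eqref{cacc} and the Cauchy--Schwarz inequality, $\int|\nabla\zeta|\le C2^j|E_j|$. On $E_{j+1}$ we have $w^a>1-N_{j+1}$, so $f_j\ge c4^{-j}$. There we also have $\psi_j\ge\psi_{j+1}>k_{j+1}$. Hence $\zeta\ge c8^{-j}$ on $E_{j+1}$, and \eqref{sob} yields
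\[
|E_{j+1}|^{(n-1)/n}\le C16^j|E_j|.
\]
It follows that $|E_j|\to0$, provided $|E_0|\le c_*$ for a small $c_*=c_*(n,p)$.

By Lemma \ref{nondeg}(4) we can fix $h=h(n,p)$ with $|\{0<u\le h\}\cap B_1|\le c_*$. On $E_0$ we have $w>\theta$ and $u_n\le Ce^{-k}$. So Lemma \ref{interiorp} gives $E_0\subset\{u<h\}$ for $k=C(1+H)$ with $C$ large. With this choice, $f_{N_\infty}(w)\le e^{k+1}u_n$ in $\Omega^+\cap B_{1/2}$. By continuity,
\[
\sqrt{1+|\nabla\varphi|^2}=1/u_n\le e^{k+1}\quad\text{on }F(u)\cap B_{1/2}. \qedhere
\]
\end{proof}

\section{Optimality of the exponential bound.}

\begin{prop}\label{sharp}
There is an absolute constant $c>0$ with the following property. For the Laplacian and every $n\ge2$, there are classical solutions as in Theorem \ref{main} with $H/R$ arbitrarily large and $|\nabla\varphi(0)|\ge e^{cH/R}$.
\end{prop}

\begin{proof}
By adding dummy variables we reduce to $n=2$, and we identify $\R^2$ with $\mathbb C$. Let $\delta=1/100$, $T\ge5$ and $\eps=\delta e^{-T}$. On the rectangle $Q=\{t+is:\ 0\le t\le1,\ |s|\le T\}$ define a holomorphic map $Z$ by
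\[
Z(0)=0,\qquad Z'(\zeta)=e^{i\Theta(\zeta)},\qquad\Theta(\zeta)=\eps\cos\zeta.
\]
Since $|\Theta|\le\eps\cosh s\le\delta$, we have $|Z'-1|\le2\delta$, so $Z$ is injective. The function $u=\operatorname{Re}Z^{-1}$ is harmonic and $u_1-iu_2=e^{-i\Theta}$. Thus $|\nabla u|=1$ where $t=0$. Also $u_2>0$, because $\operatorname{Re}\Theta=\eps\cos t\cosh s\in(0,\delta]$.

The curve $\{u=0\}$ is given by
\[
x_1(s)=-\int_0^s\sin(\eps\cosh \tau)\,d\tau,\qquad x_2(s)=\int_0^s\cos(\eps\cosh\tau)\,d\tau.
\]
Hence $\frac\eps2\sinh|s|\le|x_1(s)|\le\eps\sinh|s|\le\delta/2$. With $R=\delta/60$ this gives
\[
|x_1(T-4)|<R<|x_1(T-2)|.
\]
Take $M_2=-M_1=x_2(T-1)$. Every point of $\cC$ to the right of the curve is reached from it by a horizontal segment of length at most $\delta$. Such a segment lifts to $Q$, because $|Z'-1|\le2\delta$. Setting $u=0$ in the rest of $\cC$, we obtain a classical solution which satisfies \eqref{mono}. For this solution $(T-4)\cos\delta\le H\le T$, and
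\[
|\varphi'(0)|=\cot\eps\ge e^T\ge e^{H}.
\]
Since $R=1/6000$ does not depend on $T$, the proposition follows.
\end{proof}

\end{document}
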